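\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Low-temperature Sampling in a Random Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study sampling from the ferromagnetic Ising model with independent random external fields, a natural average-case version of a \#BIS-hard problem. On the $d$-dimensional lattice, polynomial-time algorithms are known when distant boundary conditions have vanishing influence. This leaves out the ordered phase, which exists for $d\geq3$ when the temperature is low and the disorder is weak. Contour algorithms do not reach this phase either, because rare regions of the field violate the Peierls condition at arbitrarily large scales.

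We give a polynomial-time sampler and an FPRAS for the model on the $d$-dimensional torus, for every $d\geq3$, every temperature below the critical temperature of the pure model, and all sufficiently weak disorder. We also show that correlations within a phase decay exponentially beyond a polylogarithmic distance. The proof builds on an idea of Galanis, Goldberg and Smolarova for sparse random graphs: define polymers through connectivity to a giant component, and bound the weights of the large polymers only.
\end{abstract}

\section{Introduction}

We consider sampling from a disordered spin system in a regime with long-range order. The ferromagnetic Ising model can be sampled efficiently on every graph when all external fields have the same sign \cite{JS,RW}. With fields of both signs, approximating its partition function is equivalent to \#BIS, the problem of counting independent sets in bipartite graphs \cite{GJ}. Drawing the fields at random gives the \emph{random-field Ising model} (RFIM). This is a basic model of a disordered magnet, and it also serves as a test of whether \#BIS-hardness persists on typical inputs \cite{HLPRW,EEGP}.

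The best-known property of the RFIM is that, on $\mathbb Z^d$ with $d\geq3$, long-range order survives weak disorder. This was predicted by Imry and Ma \cite{IM}. It was proved at zero and very low temperature in \cite{Imbrie,BK}, and at all temperatures below the pure critical one by Ding, Liu and Xia \cite{DLX}. The known polynomial-time algorithms for the RFIM rely on conditions that exclude long-range order, so the complexity of sampling in the ordered phase has remained open. Our main contribution is a polynomial-time algorithm at weak disorder for this entire range of temperatures.

To state the result, let $(V,E)$ be the torus $(\mathbb Z/n\mathbb Z)^d$ and let $N=n^d$. For an inverse temperature $\beta>0$ and a field $g\in\mathbb R^V$, a configuration $\sigma\in\{\pm1\}^V$ has weight
\[
w_g(\sigma)=\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v+\sum_{v\in V}g_v\sigma_v\Big).
\]
The partition function is $Z(g)=\sum_\sigma w_g(\sigma)$ and the Gibbs distribution is $\mu_g=w_g/Z(g)$. In the RFIM, $g=\eps h$, where $\eps\geq0$ is the disorder strength and the $h_v$ are i.i.d. We assume that $h_v$ is symmetric and that $\E e^{th_v}\leq e^{t^2/2}$ for all real $t$. This covers standard Gaussian fields and uniform $\pm1$ fields. We write $\beta_c(d)$ for the critical point of the zero-field model on $\mathbb Z^d$, and ``w.h.p.'' means with probability $1-o(1)$ as $n\to\infty$.

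\begin{theorem}\label{thm:main}
Let $d\geq3$ and $\beta>\beta_c(d)$. There are $\eps_0>0$ and a randomised algorithm such that, for every $\eps\in[0,\eps_0]$, the following holds w.h.p.\ over $h$. Given $\eps h$ and any $\delta\in(0,1/2)$, the algorithm runs in time $\mathrm{poly}(N,1/\delta)$. It outputs a configuration whose law is within total variation distance $\delta$ of $\mu_{\eps h}$, and a number $\hat Z$ that satisfies $\hat Z=(1\pm\delta)Z(\eps h)$ with probability at least $3/4$.
\end{theorem}

The exceptional set of fields does not depend on $\delta$, so on a typical instance the algorithm is an FPRAS. We count arithmetic operations on real numbers at unit cost, and we make no attempt to optimise the degree of the polynomial.

The algorithm treats the two phases separately. Let $M(\sigma)=\sum_v\sigma_v$. The \emph{plus phase} $\Omega^+$ consists of the configurations with $M(\sigma)>0$, and those with $M(\sigma)=0$ that have spin $+1$ at the origin. Let $Z^+(g)=\sum_{\sigma\in\Omega^+}w_g(\sigma)$ and $\pi_g=\mu_g(\cdot\mid\Omega^+)$. The complement of $\Omega^+$ is $-\Omega^+$, so
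\begin{equation}\label{eq:phases}
Z(g)=Z^+(g)+Z^+(-g).
\end{equation}
Our analysis also gives decay of correlations within a phase. Throughout, $\dist$ is the $\ell_\infty$ distance and
\[
\theta=\frac{d-1}{d-2}\in(1,2].
\]

\begin{theorem}\label{thm:decay}
Let $d\geq3$ and $\beta>\beta_c(d)$. There are $\eps_0,c,C>0$ such that, for every $\eps\in[0,\eps_0]$, the following holds w.h.p.\ over $h$. For all $u,v\in V$ with $\dist(u,v)\geq C(\log N)^\theta$,
\[
\big|\Cov_{\pi_{\eps h}}(\sigma_u,\sigma_v)\big|\leq e^{-c\dist(u,v)}.
\]
\end{theorem}

As in \cite{DLX}, the constant $\eps_0$ depends on $d$ and $\beta$. We do not reach the critical disorder strength, and we treat periodic boundary conditions only.

\subsection{Discussion and related work}

Helmuth, Lee, Perkins, Ravichandran and Wu \cite{HLPRW} gave algorithms for the RFIM on bounded-degree graphs when the field variance is large. On $\mathbb Z^d$, El Alaoui, Eldan, Gheissari and Piana \cite{EEGP} gave a polynomial-time sampler under weak spatial mixing in expectation. This kind of mixing holds for strong fields, for $\beta<\beta_c(d)$ \cite{DSS}, and for Gaussian fields in the plane \cite{DX}. It fails in the presence of long-range order. In the regime of Theorem~\ref{thm:main}, the best earlier guarantee that we know of is the $\exp(\widetilde O(N^{1/3}))$-time algorithm of Liu and Yin \cite{LY} for arbitrary log-supermodular weights. We use that algorithm as a subroutine on sets of polylogarithmic size.

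Without disorder, low-temperature lattice models can be sampled by contour expansions \cite{HPR}, and Glauber dynamics can be analysed from a ground state \cite{GSin}. The Imry--Ma heuristic shows why a random field is an obstacle to both methods. The total field in a cube of side $r$ exceeds the surface cost $r^{d-1}$ with probability about $\exp(-r^{d-2}/\eps^2)$. One therefore expects reversed droplets of side $(\log N)^{1/(d-2)}$ and surface area $(\log N)^\theta$. Contours of this size need not have small weight. Since $\theta>1$, any method that is exponential in the surface area of a droplet takes superpolynomial time. This heuristic is not used in the proofs.

Galanis and \v Stefankovi\v c \cite{GSte} recently showed how to obtain a weak Poincar\'e inequality, and hence an annealing algorithm as in \cite{HMRW}, from the disagreements between two independent samples. They work on random regular graphs, where the disagreements form tree-like components of size $O(\log n)$. Our Lemma~\ref{lem:wpi} is a version of their argument for updates of large regions.

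\subsection{Overview: polymers for two replicas}

Galanis, Goldberg and Smolarova \cite{GGS} met a similar obstacle for the random-cluster model on sparse Erd\H os--R\'enyi graphs. There, small subgraphs that do not expand prevent the cluster expansion from converging. Their solution has three parts. Polymers are defined by what is cut off from the giant component. Their weights are bounded only above a logarithmic size, which is enough to exclude large polymers by a union bound. What remains is a local problem, which is solved by other means. We follow this plan, with rare regions of the field in place of the non-expanding subgraphs.

\emph{The polymers.} Near $\beta_c$ a typical configuration is far from all-plus, so we compare two independent samples with each other. We cut the torus into blocks of constant size. In a good block, each sample has a locally giant random-cluster component, and the two samples are only weakly linked once both giants are given the spin $+1$. Polymers are formed from the bad blocks. The \emph{hull} of a polymer also includes everything that it cuts off from the giant component of its complement.

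\emph{The weights.} We remove a polymer by flipping both the spins and the field inside it, as Ding and Zhuang \cite{DZ} do. The resulting change in free energy is controlled by the multiscale argument of Fisher, Fr\"ohlich and Spencer \cite{FFS}. These tools were first combined with random-cluster coarse-graining in \cite{DLX}, to prove long-range order. We need them for two replicas, within a phase, and for many polymers at once. The outcome is that polymers larger than $(\log N)^\theta$ are exponentially unlikely.

\emph{The local problem.} A hull is too large for exhaustive search. We cover the possible hulls by polynomially many regions of volume $O((\log N)^{2\theta})$. Applying the Liu--Yin algorithm recursively to lattice separators, we can sample in polynomial time on any set of volume $(\log N)^a$ with $a<3d/(d-1)$. The two bounds are compatible because
\begin{equation}\label{eq:exponents}
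2\theta<\frac{3d}{d-1}\quad\Longleftrightarrow\quad d^2-2d-2>0,
\end{equation}
which holds for every $d\geq3$.

\section{Proof outline of Theorems~\ref{thm:main} and~\ref{thm:decay}}

Fix $d\geq3$ and $\beta>\beta_c(d)$, and let $\rho\in(0,1)$ be the spontaneous magnetisation of the zero-field model. We always assume that $n$ is large in terms of all constants. We write $B_r(v)$ for the set of vertices within distance $r$ of $v$.

\subsection{Two replicas and their swap clusters}\label{sec:swap}

We use the two-replica representation of Chayes, Machta and Redner \cite{CMR}. Let $\sigma^1,\sigma^2$ be independent samples from $\mu_g$ and put $\Delta=(\sigma^1-\sigma^2)/2$. Independently, \emph{mark} each edge with probability $1-e^{-4\beta}$. A marked edge $uv$ with $\Delta_u=\Delta_v\neq0$ is a \emph{link}. The components formed by the links on $\{v:\Delta_v\neq0\}$ are the \emph{swap clusters}. Let $\nu_g$ be the joint law of $\sigma^1$, $\sigma^2$ and the set of links.

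\begin{lemma}\label{lem:swap}
Under $\nu_g$, given $\sigma^1+\sigma^2$ and the links, the values of $\Delta$ on the swap clusters are independent uniform signs. This holds on every finite graph and for every field.
\end{lemma}
\begin{proof}
With $\bar\sigma=(\sigma^1+\sigma^2)/2$ we have $\sigma^1_u\sigma^1_v+\sigma^2_u\sigma^2_v=2\bar\sigma_u\bar\sigma_v+2\Delta_u\Delta_v$, and the field acts on $\bar\sigma$ only. Fix $\bar\sigma$ and consider an edge $uv$ with $\Delta_u\Delta_v\neq0$. If it is not a link, its factor is $e^{-2\beta}$ for all values of $\Delta_u,\Delta_v$. If it is a link, its factor is $(e^{2\beta}-e^{-2\beta})\one\{\Delta_u=\Delta_v\}$. So all $\Delta$ that are constant on the clusters have the same weight.
\end{proof}

Let $T_v$ exchange $\sigma^1$ and $\sigma^2$ on the swap cluster of $v$ and keep the links. If $\Delta_v=0$, it does nothing. By Lemma~\ref{lem:swap}, $T_v$ is an involution that preserves $\nu_g$. Let $\Sc$ be the event $\{\sigma^1,\sigma^2\in\Omega^+\}$ and let $\nu_g^+=\nu_g(\cdot\mid\Sc)$. Under $\nu^+_g$ the replicas are independent samples from $\pi_g$.

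\subsection{Blocks and hulls}

Let $K\geq2$ be an integer, to be chosen in Proposition~\ref{prop:main}, and let $m=\lfloor n/K\rfloor$. Split $\mathbb Z/n\mathbb Z$ into $m$ intervals with lengths in $[K,2K)$. Products of these intervals are the \emph{blocks} $Q_x$, indexed by $x\in\Lambda=(\mathbb Z/m\mathbb Z)^d$. Each block has at most $2^dN/m^d$ vertices. For an integer $j$, vertices at distance at most $jK$ lie in blocks at distance at most $j$.

Two blocks are \emph{adjacent} if their $\ell_\infty$ distance in $\Lambda$ is $1$. Edges and connectivity in $\Lambda$ refer to this adjacency. For $\Gamma\subseteq\Lambda$, let $V(\Gamma)$ be the union of its blocks, and let $U(\Gamma)$ be the union of the blocks within distance $20$ of $\Gamma$.

By the edge-isoperimetric inequality for grids \cite{BL}, there is $C_0=C_0(d)\geq1$ with the following property. If $A\subseteq\Lambda$, $|A|\leq\frac34m^d$, and every edge leaving $A$ has an endpoint in $\Gamma$, then
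\begin{equation}\label{eq:iso}
|A|\leq C_0|\Gamma|^{d/(d-1)}.
\end{equation}
Put $\kappa=\rho/(2^{d+4}C_0)$, and let $\gamma\subseteq\Lambda$ be connected with $|\gamma|<\kappa m^{d-1}$. Then $\Lambda\setminus\gamma$ has a \emph{giant} component, meaning one with more than $m^d/2$ blocks. Otherwise some union of its components would have size between $m^d/4$ and $3m^d/4$, contrary to \eqref{eq:iso}. Define $\hull(\gamma)$ to be the complement of this giant. It is connected, and \eqref{eq:iso} gives
\begin{equation}\label{eq:hull}
|\hull(\gamma)|\leq C_0|\gamma|^{d/(d-1)}.
\end{equation}

\subsection{Field properties}

Let $\G(k,s)$ be the family of sets of $s$ blocks all of whose components have at least $k$ blocks. Fix $b\geq1$ with $\sum_{k\geq1}\exp(-bk^{1/\theta})\leq\kappa$. A pair of integers $1\leq k\leq s\leq m^d$ is \emph{admissible} if
\[
s\geq(\log N)^\theta\qquad\text{and}\qquad s\geq m^d\exp(-bk^{1/\theta}).
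\]
Both conditions are automatic when $k\geq(\log N)^\theta$. The pairs with smaller $k$ will be used to bound the density of small polymers.

A function $\chi:\Lambda\to\{\pm1\}$ is \emph{$\Gamma$-compatible} if $\chi(x)=\chi(y)$ for all adjacent $x,y\notin\Gamma$. There are at most $2^{1+3^d|\Gamma|}$ such functions. We also view $\chi$ as a function on $V$ that is constant on blocks, and we write $\chi g$ for the pointwise product.

\begin{definition}\label{def:typical}
A field $g$ is \emph{typical} if $\max_v|g_v|\leq\log N$ and the following hold for every admissible $(k,s)$ and every $\Gamma\in\G(k,s)$.
\begin{enumerate}[(i)]
\item $\sum_{v\in U(\Gamma)}|g_v|\leq s$.
\item $Z^+(\chi g)\leq e^sZ^+(g)$ for every $\Gamma$-compatible $\chi$ with $|\chi^{-1}(-1)|\leq m^d/2$. If $s\geq\kappa m^{d-1}$, the same holds for every $\Gamma$-compatible $\chi$.
\end{enumerate}
\end{definition}

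The next two lemmas are proved in Appendix~\ref{app:field}.

\begin{lemma}\label{lem:count}
There is $C_1$, depending on $d$ and $\beta$ but not on $K$, such that $|\G(k,s)|\leq e^{C_1s}$ for all admissible $(k,s)$.
\end{lemma}

\begin{lemma}\label{lem:typical}
For every $K$ there is $\eps_0>0$ such that, for each $\eps\in[0,\eps_0]$, the field $\eps h$ is typical with probability at least $1-N^{-3}$.
\end{lemma}

\subsection{Small swap clusters and proof of Theorem~\ref{thm:decay}}

Both theorems rest on the following proposition, which is proved in Section~\ref{sec:polymers}.

\begin{proposition}\label{prop:main}
There is $K=K(d,\beta)$ such that the following holds for every typical $g$ and every integer $k$ with $(\log N)^\theta\leq k\leq\kappa m^{d-1}$. With $\nu_g^+$-probability at least $1-e^{-k}$,
\begin{enumerate}[(a)]
\item $M(\sigma^1)\geq\rho N/4$ and $M(\sigma^2)\geq\rho N/4$, and
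\item every swap cluster lies in a cube $B_K(v)$, or in $V(\hull(\gamma))$ for some connected $\gamma\subseteq\Lambda$ with $|\gamma|<k$.
\end{enumerate}
\end{proposition}

In both theorems, $\eps_0$ is the constant given by Lemma~\ref{lem:typical} for this $K$.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Suppose that $g=\eps h$ is typical and that $r=\dist(u,v)\geq16K(\log N)^\theta$. Apply Proposition~\ref{prop:main} with $k=\lfloor r/(8K)\rfloor\leq m/8$. A connected set of fewer than $k$ blocks lies in a cube of side $k$ in $\Lambda$. So does its hull, because the complement of that cube is connected and has more than $m^d/2$ blocks. Hence (b) implies that all swap clusters have diameter less than $r$. By \eqref{eq:hull} they also have $o(N)$ vertices.

Let $\mathcal U$ be the set of outcomes $y\in\Sc$ such that $T_uy\in\Sc$ and no swap cluster contains both $u$ and $v$. By (a) and (b), $\nu^+_g(\mathcal U)\geq1-e^{-k}$. The map $T_u$ preserves $\mathcal U$ and $\nu_g$, and on $\mathcal U$ it changes the sign of $\Delta_u\Delta_v$. Therefore
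\[
|\Cov_{\pi_g}(\sigma_u,\sigma_v)|=2\,\big|\nu^+_g[\Delta_u\Delta_v]\big|\leq2e^{-k}\leq e^{-r/(16K)}.\qedhere
\]
\end{proof}

\section{Small swap clusters within the plus phase}\label{sec:polymers}

\subsection{Good blocks}

Start from $\sigma^1,\sigma^2$ and the marks of Section~\ref{sec:swap}. For $i=1,2$, form an edge set $\omega^i$ by keeping each edge $uv$ with $\sigma^i_u=\sigma^i_v$ independently with probability $p=1-e^{-2\beta}$. Let $\Pb_g$ be the joint law of all these variables, and let $\Pb^+_g=\Pb_g(\cdot\mid\Sc)$. Then
\begin{equation}\label{eq:density}
\frac{d\Pb_g^+}{d\Pb_0}=\one_{\Sc}\,e^{g\cdot\sigma^1+g\cdot\sigma^2}\,\frac{Z(0)^2}{Z^+(g)^2}.
\end{equation}
Under $\Pb_0$, each pair $(\sigma^i,\omega^i)$ follows the Edwards--Sokal coupling \cite{Grimmett}. That is, $\omega^i$ has the random-cluster law with parameters $p$ and $q=2$, and given $\omega^i$ its clusters carry independent uniform spins. Fix a vertex $z_x$ in each block $Q_x$.

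\begin{definition}\label{def:good}
A block $x$ is \emph{good} if the following hold, and \emph{bad} otherwise.
\begin{enumerate}[(G1)]
\item For $i=1,2$, the restriction of $\omega^i$ to $B_{10K}(z_x)$ has exactly one cluster of diameter at least $K$, and this cluster joins $B_K(z_x)$ to the boundary of $B_{10K}(z_x)$. We call it the \emph{local giant}, and call its spin the \emph{label} $\lambda^i(x)$.
\item For $i=1,2$, we have $\lambda^i(x)\sum_{v\in Q_x}\sigma^i_v\geq\rho|Q_x|/2$.
\item If links are formed from the marks and the pair $(\lambda^1(x)\sigma^1,\lambda^2(x)\sigma^2)$, then no path of links joins a vertex $v\in Q_x$ to a vertex at distance $K$ from $v$.
\end{enumerate}
\end{definition}

Goodness is unchanged when one replica is flipped, so a block inside a reversed droplet can be good. The next lemma concerns the zero-field model only. We deduce it from known results in Appendix~\ref{app:good}.

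\begin{lemma}\label{lem:good}
For every $\eta\in(0,1)$ there is $K$ such that the following holds. Let $S\subseteq\Lambda$ be such that the cubes $B_{20K}(z_x)$, $x\in S$, are disjoint. Condition $\Pb_0$ on any values of $\omega^1,\omega^2$ on the edges that are not inside these cubes. Then the probability that all blocks of $S$ are bad is at most $\eta^{|S|}$.
\end{lemma}

\begin{observation}\label{obs:giant}
Let $x$ be good and $\dist(v,z_x)\leq5K$. If a path in $\omega^i$ joins $v$ to a vertex at distance at least $K$ from $v$, then $v$ is in the local giant of $x$ in $\omega^i$. In particular, adjacent good blocks have the same labels.
\end{observation}
\begin{proof}
Stop the path when it first reaches distance $K$ from $v$. It then lies in $B_{10K}(z_x)$ and has diameter at least $K$. If $y$ is good and adjacent to $x$, apply this to a vertex $v\in B_K(z_y)$ in the local giant of $y$.
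\end{proof}

\subsection{Polymers}

\begin{definition}\label{def:polymer}
A \emph{polymer} is a component of the set of blocks within distance $25$ of a bad block. From now on we set $\lambda^1=\lambda^2=+1$ on all blocks of polymers, and keep the labels of the other blocks.

Let $\Gamma$ be a union of polymers. A \emph{gauge} for $(\Gamma,\lambda^i)$ is a $\Gamma$-compatible function $\chi$ such that $\chi(x)\chi(y)=\lambda^i(x)\lambda^i(y)$ for every edge $xy$ that meets $\Gamma$.
\end{definition}

A gauge specifies which blocks to flip so that the label becomes constant around each polymer of $\Gamma$.

\begin{lemma}\label{lem:gauge}
Let $\lambda\in\{\lambda^1,\lambda^2\}$. For every polymer $\gamma$ with $|\gamma|<m^{d-1}$ there is a gauge $\chi_\gamma$ for $(\gamma,\lambda)$. If $\Gamma$ is a union of polymers that includes all those of size at least $m^{d-1}$, then $\lambda\prod_{\gamma\not\subseteq\Gamma}\chi_\gamma$ is a gauge for $(\Gamma,\lambda)$.
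\end{lemma}
\begin{proof}
Give an edge $xy$ the sign $\lambda(x)\lambda(y)$ if it meets $\gamma$, and the sign $+1$ otherwise. A gauge exists if the signs have product $+1$ around every cycle. The cycle space of $\Lambda$ over $\mathbb F_2$ is generated by the triangles together with any one straight loop in each coordinate direction. Each direction has $m^{d-1}$ disjoint straight loops, so we may choose loops that avoid $\gamma$.

It remains to check the triangles that meet $\gamma$. Such a triangle meets no other polymer. If one of its edges misses $\gamma$, then that edge joins two blocks outside all polymers, and these have equal labels by Observation~\ref{obs:giant}. So all three edges have sign $\lambda(x)\lambda(y)$, and the product is $+1$.

The second claim follows because each edge meets at most one polymer, and $\lambda(x)=\lambda(y)$ on edges that meet none.
\end{proof}

\begin{lemma}\label{lem:nested}
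If $\gamma,\gamma'$ are distinct polymers of size less than $\kappa m^{d-1}$, then their hulls are either nested, or disjoint and non-adjacent.
\end{lemma}
\begin{proof}
Each of the two polymers lies in one component of the complement of the other. If $\gamma'\subseteq\hull(\gamma)$, then the giant of $\Lambda\setminus\gamma$ avoids $\gamma'$, so it lies in the giant of $\Lambda\setminus\gamma'$. Hence $\hull(\gamma')\subseteq\hull(\gamma)$. The case $\gamma\subseteq\hull(\gamma')$ is symmetric.

Otherwise each polymer lies in the giant of the complement of the other. The connected set $\hull(\gamma)$ then avoids $\gamma'$ and contains $\gamma$, so it is disjoint from $\hull(\gamma')$. An edge between the two hulls would have to join $\gamma$ to $\gamma'$, which is impossible.
\end{proof}

\subsection{The probability of a set of polymers}

Removing a polymer by direct surgery would cost about $K^{d-1}$ in energy per block, which is more than Lemma~\ref{lem:good} gains. We avoid this cost by conditioning on the edges outside the polymer and re-randomising only the spins of the few clusters that leave it.

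\begin{lemma}\label{lem:peierls}
Let $\eta$ and $K$ be as in Lemma~\ref{lem:good}. Fix $\Gamma\subseteq\Lambda$ with $|\Gamma|=s\geq1$ and $\Gamma$-compatible functions $\chi^1,\chi^2$, and write $U=U(\Gamma)$. Let $\mathcal E$ be the event that $\Gamma$ is a union of polymers and $\chi^i$ is a gauge for $(\Gamma,\lambda^i)$ for $i=1,2$. Then, for every field $g$,
\[
\Pb^+_g(\mathcal E)\leq\Big(2\cdot4^{41^d}\eta^{1/151^d}\Big)^{s}\exp\Big(4\sum_{v\in U}|g_v|\Big)\frac{Z(\chi^1g)Z(\chi^2g)}{Z^+(g)^2}.
\]
If $\mathcal E$ is intersected with the event that $\sum_{v\notin U}\chi^i_v\sigma^i_v>|U|$ for $i=1,2$, then the bound holds with $Z^+(\chi^ig)$ in place of $Z(\chi^ig)$.
\end{lemma}
\begin{proof}
Let $R=V(\Gamma)$ and $W=V\setminus U$, and let $E_R$ be the set of edges with both endpoints in $R$. The \emph{outer data} of a replica $(\sigma,\omega)$ is the pair $X=(\omega\setminus E_R,\sigma|_W)$. For $\xi\subseteq E\setminus E_R$, let $c(\xi)$ be the number of clusters of $(V,\xi)$ that meet $W$ but not $R$, and put
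\[
q(\xi)=\Pb_0(\omega\setminus E_R=\xi)\,2^{-c(\xi)}.
\]

\emph{Step 1: an upper bound.} On $\mathcal E$, take a maximal set $S$ of bad blocks in $\Gamma$ at mutual distance more than $50$. Every block of $\Gamma$ is within distance $75$ of $S$, so $|S|\geq s/151^d$. The cubes $B_{20K}(z_x)$, $x\in S$, are disjoint and lie in $R$. There are at most $2^s$ choices for $S$.

For a fixed $S$, whether its blocks are bad is determined by $\omega^1,\omega^2$, the marks and the spins in $R$. Given these, the clusters that miss $R$ still have independent uniform spins. Lemma~\ref{lem:good} therefore gives
\begin{equation}\label{eq:upper}
\Pb_0\big(\mathcal E,\ X^1=(\xi^1,a^1),\ X^2=(\xi^2,a^2)\big)\leq2^s\eta^{s/151^d}q(\xi^1)q(\xi^2).
\end{equation}

\emph{Step 2: a lower bound.} Fix an outcome in $\mathcal E$ and one of its replicas $(\sigma,\omega)$, with labels $\lambda$, gauge $\chi$ and outer data $(\xi,a)$. We claim that
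\begin{equation}\label{eq:lower}
\Pb_0\big(X=(\xi,\chi a)\big)\geq2^{-41^ds}q(\xi).
\end{equation}
Since cluster spins are independent and uniform, it is enough to prove two facts about every edge set $\tilde\omega$ with $\tilde\omega\setminus E_R=\xi$:
\begin{enumerate}[(1)]
\item at most $41^ds$ clusters of $\tilde\omega$ meet both $R$ and $W$;
\item $\chi a$ takes the same value on any two vertices of $W$ that are connected in $\tilde\omega$.
\end{enumerate}

For (1), note that $\dist(R,W)>20K$. So such a cluster contains a vertex $v$ with $\dist(v,R)=13K$. The block $y$ of $v$ is outside $\Gamma$ and within distance $13$ of it. It is good, since otherwise it would belong to a polymer of $\Gamma$. The cube $B_{10K}(z_y)$ misses $R$, so $\tilde\omega$ and $\omega$ agree in it. By Observation~\ref{obs:giant}, $v$ is in the local giant of $y$. Thus $y$ determines the cluster, and there are at most $41^ds$ choices for $y$.

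For (2), define $\psi=\chi$ on $R$ and $\psi=\chi a$ on $W$. Since $\lambda=+1$ on polymers, $\psi$ is constant on $V(\gamma)$ for each polymer $\gamma\subseteq\Gamma$. In particular, it agrees at the two ends of each edge of $E_R$. Cut a path of $\tilde\omega$ at its visits to $R$. We then only need to show that $\psi_u=\psi_w$ whenever $u,w\in R\cup W$ are joined by a path in $\xi$ with no internal vertex in $R$. Along this path $\sigma$ is constant, and $\chi$ has a single value $\chi_0$ on the vertices outside $R$.

If $u$ and $w$ lie in the same polymer, there is nothing to prove. In all other cases we show that $\psi$ equals $\sigma\chi_0$ at both ends. This is clear for an end in $W$. Suppose that an end, say $u$, lies in a block $x\in\Gamma$. Then $\dist(u,w)>K$. The next vertex of the path lies in a block $y\notin\Gamma$ adjacent to $x$, and this block is in no polymer. Observation~\ref{obs:giant} gives $\sigma_u=\lambda(y)$. By the gauge property,
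\[
\psi_u=\chi(x)=\lambda(y)\chi(y)=\sigma_u\chi_0.
\]
This proves (2), and hence \eqref{eq:lower}.

\emph{Step 3: the field.} Let $H=\sum_{v\in U}|g_v|$, and let $\mathcal X^i$ be the set of values that $X^i$ takes on $\mathcal E$. By \eqref{eq:density}, \eqref{eq:upper} and \eqref{eq:lower},
\[
\Pb^+_g(\mathcal E)\leq\Big(2\cdot4^{41^d}\eta^{1/151^d}\Big)^{s}\frac{e^{2H}Z(0)^2}{Z^+(g)^2}\prod_{i=1}^2\ \sum_{(\xi,a)\in\mathcal X^i}e^{\sum_{v\in W}g_va_v}\,\Pb_0\big(X=(\xi,\chi^ia)\big).
\]
The map $(\xi,a)\mapsto(\xi,\chi^ia)$ is injective, and $g_va_v=(\chi^ig)_v(\chi^ia)_v$. So the $i$th sum is at most $e^H$ times the $\Pb_0$-expectation of $e^{(\chi^ig)\cdot\sigma}$. That expectation is $Z(\chi^ig)/Z(0)$, which gives the first claim. Under the extra condition, every configuration that equals $\chi^ia$ on $W$ belongs to $\Omega^+$. The expectation can then be restricted to $\Omega^+$, which gives the second claim.
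\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Let $\Gamma_j$ be the union of the polymers with at least $j$ blocks, and let $\mathcal M$ be the event in (a). We first show that, for a suitable $\eta$ and every admissible $(j,s)$ with $j\leq m^{d-1}$,
\begin{equation}\label{eq:tail}
\begin{aligned}
\Pb_g^+(|\Gamma_j|=s)&\leq e^{-2s}&&\text{if }s\geq\kappa m^{d-1},\\
\Pb_g^+(|\Gamma_j|=s,\ \mathcal M)&\leq e^{-2s}&&\text{if }s<\kappa m^{d-1}.
\end{aligned}
\end{equation}
If $|\Gamma_j|=s$, then $\Gamma_j\in\G(j,s)$, and Lemma~\ref{lem:gauge} provides gauges $\chi^1,\chi^2$ for it. Changing their signs if necessary, we may assume that each equals $-1$ on at most half of the blocks. We apply Lemma~\ref{lem:peierls} to every possible triple $(\Gamma,\chi^1,\chi^2)$.

If $s\geq\kappa m^{d-1}$, then \eqref{eq:phases} and Definition~\ref{def:typical}(ii) give $Z(\chi^ig)\leq2e^sZ^+(g)$. If $s<\kappa m^{d-1}$, then \eqref{eq:iso} shows that $\chi^i=-1$ on at most $2^dC_0\kappa N=\rho N/16$ vertices. Also $|U|=o(N)$. So on $\mathcal M$ we have
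\[
\sum_{v\notin U}\chi^i_v\sigma^i_v\geq\rho N/4-\rho N/8-|U|>|U|.
\]
The second form of Lemma~\ref{lem:peierls} then applies, and $Z^+(\chi^ig)\leq e^sZ^+(g)$. By Lemma~\ref{lem:count} and Definition~\ref{def:typical}(i), the probability in either case is at most
\[
e^{C_1s}\cdot4^{1+3^ds}\cdot\Big(2\cdot4^{41^d}\eta^{1/151^d}\Big)^{s}\cdot e^{4s}\cdot4e^{2s}.
\]
Since $C_1$ does not depend on $K$, we can choose $\eta=\eta(d,\beta)$ so that this is at most $e^{-2s}$. We then take $K$ from Lemma~\ref{lem:good}. This proves \eqref{eq:tail}.

Let $\mathcal A$ be the event that
\[
|\Gamma_j|<\max\big\{\kappa m^{d-1},\ m^d\exp(-bj^{1/\theta})\big\}\qquad\text{for all }j\leq m^{d-1}.
\]
If this fails at $j$, then $(j,|\Gamma_j|)$ is admissible. So $\Pb^+_g(\mathcal A^c)\leq\sum_{s\geq\kappa m^{d-1}}se^{-2s}$.

We next show that $\mathcal A\cap\Sc$ implies $\mathcal M$. Let $j_1$ be the least $j$ with $m^d\exp(-bj^{1/\theta})\leq\kappa m^{d-1}$, so $j_1=O((\log m)^\theta)$. On $\mathcal A$ we have $|\Gamma_{j_1}|<\kappa m^{d-1}$, and hence every polymer has a hull. Moreover,
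\[
\sum_\gamma|\gamma|^{d/(d-1)}\leq|\Gamma_{j_1}|^{d/(d-1)}+\sum_{|\gamma|<j_1}|\gamma|^2\leq\kappa m^d+\sum_{j<j_1}|\Gamma_j|\leq2\kappa m^d.
\]
By \eqref{eq:hull}, the hulls contain at most $2^{d+1}C_0\kappa N=\rho N/8$ vertices in total.

Fix $i$, and normalise each gauge $\chi_\gamma$ to equal $+1$ on the giant of $\Lambda\setminus\gamma$. By Lemma~\ref{lem:gauge} with $\Gamma=\emptyset$, the function $\lambda^i\prod_\gamma\chi_\gamma$ is a constant $\lambda_0$. So every block outside the hulls is good and has $\lambda^i=\lambda_0$. By (G2),
\[
\lambda_0M(\sigma^i)\geq\tfrac\rho2\big(1-\tfrac\rho8\big)N-\tfrac\rho8N\geq\rho N/4.
\]
Since $\sigma^i\in\Omega^+$, we must have $\lambda_0=+1$. Thus $\mathcal M$ holds, and both labels equal $+1$ outside the hulls.

Every pair $(k,s)$ with $k\leq s\leq m^d$ is admissible. So \eqref{eq:tail} gives
\[
\Pb^+_g\big(\mathcal A^c\text{ or }\Gamma_k\neq\emptyset\big)\leq\sum_{s\geq k}(s+1)e^{-2s}\leq e^{-k}.
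\]
Finally, suppose that $\mathcal A$ holds and $\Gamma_k=\emptyset$. If a swap cluster contains a vertex $v$ outside the hulls, then it lies in $B_K(v)$ by (G3). Otherwise the blocks that it meets form a connected subset of the union of the hulls. By Lemma~\ref{lem:nested}, they lie in a single hull. This proves (b).\qed

\section{Fast convergence of the region dynamics and proof of Theorem~\ref{thm:main}}

By \eqref{eq:exponents}, we can fix $a$ with $2\theta<a<3d/(d-1)$. Put $L=\log(N/\delta)$, so that the target running time is $e^{O(L)}$.

For $S\subseteq V$ and a configuration $\tau$ on $V\setminus S$, let $\mu_S^\tau$ be the law of $\sigma|_S$ under $\mu_g$ given $\tau$. Let $Z_S^\tau$ be its partition function, which includes only the edges that meet $S$ and the fields in $S$. The next lemma needs no randomness in the field. It is proved in Appendix~\ref{app:local}.

\begin{lemma}\label{lem:local}
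Fix $a<3d/(d-1)$ and $c\geq1$. There is an algorithm that, given $L\geq\log N$, a field with $\max_v|g_v|\leq L$, a set $S$ with $|S|\leq cL^a$ and a configuration $\tau$, runs in time $e^{O(L)}$ and does the following. It samples from $\mu_S^\tau$ within total variation distance $e^{-cL}$. With probability at least $1-e^{-cL}$, it also estimates $\log Z_S^\tau$ within additive error $e^{-cL}$.
\end{lemma}

If $N\leq L^a$, Theorem~\ref{thm:main} follows by taking $S=V$. So we assume from now on that $N>L^a$. Put
\[
k=\lceil L^\theta\rceil,\qquad\ell=\lceil L^{1/(d-2)}\rceil.
\]
Then $\ell\leq m$ and $(\log N)^\theta\leq k\leq\sqrt N+1\leq\kappa m^{d-1}$. Since $\theta>1$, the error $e^{-k}$ in Proposition~\ref{prop:main} is smaller than $e^{-cL}$ for every constant $c$.

Partition $\Lambda$ into a grid of boxes, called \emph{tiles}, with sides in $[\ell,2\ell)$. A connected set $\gamma$ with $|\gamma|<k$ is covered by a walk with at most $2k$ steps, so it meets $O(1+k/\ell)=O(L)$ tiles. Any other tile that meets $\hull(\gamma)$ is contained in it. By \eqref{eq:hull}, there are $O(k^{d/(d-1)}/\ell^d)=O(1)$ such tiles. Hence there is a constant $C_2$ such that each set in Proposition~\ref{prop:main}(b) is covered by a connected set of at most $C_2L$ tiles.

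Call the vertex set of any connected set of at most $C_2L$ tiles a \emph{region}, and let $\F$ be the family of regions. Each region is described by a walk of length $O(L)$ on the tiles. So $|\F|=e^{O(L)}$, and $\F$ can be listed in that time. Every region has $O(L\ell^d)=O(L^{2\theta})$ vertices. This is at most $L^a$ and less than $\rho N/8$.

The \emph{region dynamics} $P$ picks $S\in\F$ uniformly and resamples the spins in $S$ from $\pi_g$, given the other spins. For $f:\Omega^+\to\mathbb R$, let $f_S$ be the conditional expectation of $f$ under $\pi_g$ given the spins outside $S$. The operator $P$ is the average of the orthogonal projections $f\mapsto f_S$. So it is reversible with spectrum in $[0,1]$, and its Dirichlet form is
\[
\mathcal D(f)=\frac{\pi_g[\Phi]}{|\F|},\qquad\text{where }\Phi=\sum_{S\in\F}(f-f_S)^2.
\]

\begin{lemma}\label{lem:wpi}
If $g$ is typical, then every $f:\Omega^+\to[0,1]$ satisfies
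\[
\Var_{\pi_g}(f)\leq2N|\F|\,\mathcal D(f)+Ne^{-k}.
\]
\end{lemma}
\begin{proof}
Let $G=f(\sigma^1)-f(\sigma^2)$ on $\Sc$ and $G=0$ elsewhere. Exchanging the replicas on all swap clusters changes the sign of $G$. So $G$ has mean zero given $\sigma^1+\sigma^2$ and the links. By Lemma~\ref{lem:swap} and the Poincar\'e inequality for independent uniform signs,
\begin{equation}\label{eq:cube}
2\nu_g(\Sc)\Var_{\pi_g}(f)=\nu_g[G^2]\leq\frac14\sum_{v\in V}\nu_g\big[(G-G\circ T_v)^2\big].
\end{equation}
Let $\Tc\subseteq\Sc$ be the event of Proposition~\ref{prop:main}. If $y\in\Tc$, then every swap cluster lies in a region. Regions have fewer than $\rho N/8$ vertices, so $T_vy\in\Sc$.

Fix $v$ and an outcome $y$. Write $\sigma^1,\sigma^2$ for the replicas in $y$ and $\tau^1,\tau^2$ for those in $T_vy$. If both outcomes are in $\Tc$, then $\sigma^i$ and $\tau^i$ agree outside some region $S$. Hence $f_S(\sigma^i)=f_S(\tau^i)$, and
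\[
(G(y)-G(T_vy))^2\leq4\big(\Phi(\sigma^1)+\Phi(\sigma^2)+\Phi(\tau^1)+\Phi(\tau^2)\big).
\]
If neither outcome is in $\Sc$, the difference is zero. In every other case one of the two is in $\Sc\setminus\Tc$, and the squared difference is at most $4$. Since $T_v$ preserves $\nu_g$,
\[
\nu_g\big[(G-G\circ T_v)^2\big]\leq\nu_g(\Sc)\big(16\,\pi_g[\Phi]+8e^{-k}\big).
\]
Substituting this into \eqref{eq:cube} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We anneal in the disorder strength. Let $g=\eps h$ and $g_i=(i/N)g$ for $0\leq i\leq N$. By Lemma~\ref{lem:typical} and the symmetry of $h$, all the fields $\pm g_i$ are typical with probability at least $1-1/N$. Assume that they are. Write $\pi_i=\pi_{g_i}$, and let $P_i$ be the region dynamics for $\pi_i$. Definition~\ref{def:typical}(i) with $\Gamma=\Lambda$ gives $\sum_v|g_v|\leq N$, so $\pi_{i-1}\leq e^2\pi_i$.

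\emph{One stage.} Let $f=e^{-2}\pi_{i-1}/\pi_i$, $A=2N|\F|$ and $v_t=\Var_{\pi_i}(P_i^tf)$. Each $P_i^tf$ takes values in $[0,1]$. Since the spectrum of $P_i$ is in $[0,1]$, Lemma~\ref{lem:wpi} gives
\[
v_t-v_{t+1}\geq\mathcal D(P_i^tf)\geq(v_t-Ne^{-k})/A.
\]
Hence $v_t\leq e^{-t/A}+Ne^{-k}$. With $T=\lceil30AL\rceil=e^{O(L)}$, reversibility and Cauchy--Schwarz give
\[
\|\pi_{i-1}P_i^T-\pi_i\|_{\mathrm{TV}}\leq e^2\sqrt{v_T}\leq e^{-11L}.
\]
We implement each step by Lemma~\ref{lem:local}, ignoring the restriction to $\Omega^+$. That restriction has no effect when the current state has $M\geq\rho N/4$. Since $\pi_{i-1}P_i^t\leq e^2\pi_i$ for all $t$, Proposition~\ref{prop:main}(a) shows that the implementation adds an error of at most $T(e^{2-k}+e^{-cL})$. So, for a large enough constant $c$, the implemented stage maps $\pi_{i-1}$ to within $e^{-10L}$ of $\pi_i$.

\emph{Sampling a phase.} We sample $\mu_0$ within distance $e^{-10L}$ by the polynomial-time algorithm for the zero-field ferromagnetic Ising model \cite{JS,RW}. Flipping all spins when necessary gives a sample from $\pi_0$ with the same error. Errors add over the stages. So each $\pi_i$ can be sampled within distance $e^{-8L}$ in time $e^{O(L)}$.

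\emph{Counting.} We estimate $Z^+(0)=Z(0)/2$ by the FPRAS of \cite{JS}. Next,
\[
Z^+(g_i)/Z^+(g_{i-1})=\pi_{i-1}\big[e^{g\cdot\sigma/N}\big],
\]
and the integrand lies in $[e^{-1},e]$. By Hoeffding's inequality, $O(N^2\delta^{-2}L)$ exact samples estimate this ratio within relative error $\delta/N$, except with probability $e^{-3L}$. We use at most $e^{5L}$ samples in all, so replacing them by approximate samples adds at most $e^{-3L}$ to the failure probability. This gives $Z^+(g)$ within relative error $O(\delta)$ with probability $1-O(\delta)$. We do the same for $-g$ and apply \eqref{eq:phases}.

\emph{Sampling the full distribution.} Choose a sign $\iota\in\{\pm1\}$ with probability proportional to the estimate of $Z^+(\iota g)$. Sample $\sigma$ from $\pi_{\iota g}$ and output $\iota\sigma$. The law of the output is within $O(\delta)$ of $\mu_g$. Dividing $\delta$ by a constant completes the proof.
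\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Bod} T. Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132, 2005.
\bibitem{BL} B. Bollob\'as and I. Leader. Edge-isoperimetric inequalities in the grid. \emph{Combinatorica} 11, 1991.
\bibitem{BK} J. Bricmont and A. Kupiainen. Phase transition in the 3d random field Ising model. \emph{Comm. Math. Phys.} 116, 1988.
\bibitem{CMR} L. Chayes, J. Machta and O. Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93, 1998.
\bibitem{DLX} J. Ding, Y. Liu and A. Xia. Long range order for three-dimensional random field Ising model throughout the entire low temperature regime. arXiv:2209.13998.
\bibitem{DSS} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem{DX} J. Ding and J. Xia. Exponential decay of correlations in the two-dimensional random field Ising model. \emph{Invent. Math.} 224, 2021.
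\bibitem{DZ} J. Ding and Z. Zhuang. Long range order for random field Ising and Potts models. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{DGR} H. Duminil-Copin, S. Goswami and A. Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374, 2020.
\bibitem{EEGP} A. El Alaoui, R. Eldan, R. Gheissari and A. Piana. Fast relaxation of the random field Ising dynamics. arXiv:2311.06171.
\bibitem{FFS} D. S. Fisher, J. Fr\"ohlich and T. Spencer. The Ising model in a random magnetic field. \emph{J. Stat. Phys.} 34, 1984.
\bibitem{GGS} A. Galanis, L. A. Goldberg and P. Smolarova. Low-temperature sampling on sparse random graphs. arXiv preprint, 2025.
\bibitem{GSte} A. Galanis and D. \v Stefankovi\v c. Low-temperature sampling via equilibrium disagreements. arXiv:2611.08416.
\bibitem{GSin} R. Gheissari and A. Sinclair. Low-temperature Ising dynamics with random initializations. \emph{STOC}, 2022.
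\bibitem{GJ} L. A. Goldberg and M. Jerrum. The complexity of ferromagnetic Ising with local fields. \emph{Combin. Probab. Comput.} 16, 2007.
\bibitem{Grimmett} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{HLPRW} T. Helmuth, H. Lee, W. Perkins, M. Ravichandran and Q. Wu. Approximation algorithms for the random field Ising model. \emph{SIAM J. Discrete Math.} 37, 2023.
\bibitem{HPR} T. Helmuth, W. Perkins and G. Regts. Algorithmic Pirogov--Sinai theory. \emph{STOC}, 2019.
\bibitem{HMRW} B. Huang, S. Mohanty, A. Rajaraman and D. X. Wu. Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. \emph{STOC}, 2025.
\bibitem{Imbrie} J. Z. Imbrie. The ground state of the three-dimensional random-field Ising model. \emph{Comm. Math. Phys.} 98, 1985.
\bibitem{IM} Y. Imry and S.-K. Ma. Random-field instability of the ordered state of continuous symmetry. \emph{Phys. Rev. Lett.} 35, 1975.
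\bibitem{JS} M. Jerrum and A. Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22, 1993.
\bibitem{KR} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10, 1980.
\bibitem{Kon} A. Kontorovich. Concentration in unbounded metric spaces and algorithmic stability. \emph{ICML}, 2014.
\bibitem{LY} J. Liu and Y. Yin. Approximating \#BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657.
\bibitem{Pis} A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem{RW} D. Randall and D. Wilson. Sampling spin configurations of an Ising system. \emph{SODA}, 1999.
\end{thebibliography}

\appendix

\section{Proofs of the field properties}\label{app:field}

In this appendix, $c$ and $C$ denote positive constants that depend on $d$ and $\beta$ but not on $K$. We use the bound $\sum_{i\leq y}\binom Di\leq(e(1+D/y))^y$, valid for real $y>0$. Recall that an admissible pair satisfies $\log(m^d/s)\leq bk^{1/\theta}$.

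\begin{lemma}\label{lem:net}
Let $(k,s)$ be admissible and let $1\leq\ell\leq k$ be an integer. Each $\Gamma\in\G(k,s)$ has a subset of at most $3s/\ell$ blocks, its \emph{skeleton}, such that every block of $\Gamma$ is at distance less than $\ell$ from it. The skeletons can be chosen from a family of size at most
\[
\exp\big(Csk^{-1/(d-1)}+C(s/\ell)\log(2\ell)\big).
\]
\end{lemma}
\begin{proof}
Traverse each component $\gamma$ by a walk with at most $2|\gamma|$ terms. Keep every $\ell$th term, starting with the first, which we call the root. This keeps at most $3|\gamma|/\ell$ terms.

There are at most $s/k$ roots. So the logarithm of the number of possible root sets is at most
\[
(s/k)\big(2+\log(km^d/s)\big)\leq Csk^{1/\theta-1}=Csk^{-1/(d-1)}.
\]
Given the roots, the skeleton is described by a word of length at most $3s/\ell$. Each letter is one of $(2\ell+1)^d$ displacements or an instruction to move to the next root.
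\end{proof}

Taking $\ell=1$ proves Lemma~\ref{lem:count}.

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Let $g=\eps h$ with $0<\eps\leq1$; the case $\eps=0$ is trivial. The bound on $\max_v|g_v|$ fails with probability at most $2Ne^{-(\log N)^2/2}$. There are at most $N^2$ admissible pairs, so it suffices to show that (i) and (ii) fail with probability at most $N^{-8}$ for each of them. Fix $(k,s)$, and put $t=10s^{1/\theta}\geq10\log N$.

For (i), use $\E e^{|h_v|}\leq e^2$ and $|U(\Gamma)|\leq(82K)^ds$. By Markov's inequality and Lemma~\ref{lem:count}, the failure probability is at most $\exp(C_1s+2(82K)^ds-s/\eps)$. This is at most $e^{-t}$ for small $\eps$.

For (ii), and for $A\subseteq\Lambda$, let $F(A)$ be the value of $\log Z^+$ at the field obtained from $g$ by changing its sign on $V(A)$.

\emph{Increments.} We claim that, for $A\neq A'$ and $x>0$,
\begin{equation}\label{eq:increment}
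\Pr\big(F(A)-F(A')>x\big)\leq\exp\Big(-\frac{x^2}{16\eps^2(2K)^d|A\triangle A'|}\Big).
\end{equation}
As in \cite{DZ}, condition on $h$ outside $Y=V(A\triangle A')$. The difference $F(A)-F(A')$ changes sign under $h|_Y\mapsto-h|_Y$, so it has conditional mean zero. It is also $2\eps$-Lipschitz in each coordinate. For any $2\eps$-Lipschitz $\varphi$ and an independent copy $h_v'$ of $h_v$, symmetrisation (as in \cite{Kon}) gives
\[
\E e^{r(\varphi(h_v)-\E\varphi(h_v))}\leq\E\cosh\big(2\eps r(h_v-h_v')\big)\leq e^{4\eps^2r^2}.
\]
Applying this to the Doob martingale over $Y$ and optimising $r$ proves \eqref{eq:increment}.

\emph{Coarse-graining.} Identify $\Lambda$ with $\{0,\dots,m-1\}^d$ and let $J=\lceil\log_2m\rceil$. For $0\leq j\leq J$, cut $[0,m)$ into $2^{J-j}$ equal half-open intervals. Their products partition $\Lambda$ into \emph{level-$j$ cells}, and we discard the empty ones. These partitions are nested, and level-$j$ cells have sides between $2^{j-1}$ and $2^j$.

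Let $\Gamma\in\G(k,s)$, let $\chi$ be $\Gamma$-compatible, and put $A=\chi^{-1}(-1)$. Let $A_j$ be the union of the level-$j$ cells in which $A$ has a strict majority. Then $A_0=A$ and $A_J\in\{\emptyset,\Lambda\}$.

For $j\geq1$, call a level-$j$ cell \emph{active} if $A_j$ and $A_{j-1}$ differ in it. An active cell contains at least $c2^{jd}$ blocks of $A$ and at least $c2^{jd}$ blocks outside $A$. By isoperimetry in a box, it contains at least $c2^{j(d-1)}$ edges leaving $A$, and hence at least $c2^{j(d-1)}$ blocks of $\Gamma$. Put $u_j=s2^{-j(d-1)}$. It follows that there are at most $Cu_j$ active cells at level $j$, and that
\begin{equation}\label{eq:step}
|A_j\triangle A_{j-1}|\leq Cs2^j,\qquad A_j=A_{j-1}\ \text{ unless }\ 2^j\leq Cs^{1/(d-1)}.
\end{equation}

\emph{Entropy.} Let $e^{H_j}$ be the number of possibilities, over all $\Gamma$ and $\chi$, for the set of active level-$j$ cells together with the trace of $A_{j-1}$ on them. The traces contribute at most $Cu_j$ to $H_j$. Let $j_0=\lceil(\log_2k)/(d-1)\rceil$.

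If $j\geq j_0$, choose the active cells from among all cells, of which there are at most $(2m)^d2^{-jd}$. This gives
\[
H_j\leq Cu_j\big(1+\log(m^d/s)\big)\leq Cu_jk^{1/\theta}\leq Cs2^{-j}2^{-(d-2)(j-j_0)}.
\]
If $j<j_0$, apply Lemma~\ref{lem:net} with $\ell=2^{j(d-1)}\leq k$. Given the skeleton, at most $3u_j(2\ell+1)^d$ cells can meet $\Gamma$. Choosing the active cells from among these gives
\[
H_j\leq Csk^{-1/(d-1)}+Cju_j\leq Cs2^{-j}\big(2^{-(j_0-j)}+j2^{-(d-2)j}\big).
\]
Since $d\geq3$, in both cases $H_j\leq Cs2^{-j}\alpha_j$, where $\alpha_j=2^{-|j-j_0|}+j2^{-j}$. Note that $\sum_j\sqrt{\alpha_j}\leq C$.

\emph{Chaining.} The pair $(A_{j-1},A_j)$ takes at most $2\exp(\sum_{i\geq j}H_i)$ values. Apply \eqref{eq:increment}, \eqref{eq:step} and a union bound. Except with probability $2Je^{-t}$, all these pairs at all levels satisfy
\[
F(A_{j-1})-F(A_j)\leq C\eps K^{d/2}\Big(s2^j\Big(t+\sum_{i\geq j}H_i\Big)\Big)^{1/2}.
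\]
We sum this over the levels with $2^j\leq Cs^{1/(d-1)}$. Since $\frac1{d-1}+\frac1\theta=1$, we have $\sum_j\sqrt{s2^jt}\leq Cs$. Also,
\[
\sum_j\sum_{i\geq j}\sqrt{s2^jH_i}\leq C\sum_i\sqrt{s2^iH_i}\leq Cs.
\]
Hence $F(A)-F(A_J)\leq C\eps K^{d/2}s$.

If $|A|\leq m^d/2$, then $A_J=\emptyset$. If $s\geq\kappa m^{d-1}$, then $m^dt\leq Cs^2$, so \eqref{eq:increment} gives $F(\Lambda)-F(\emptyset)\leq C\eps K^{d/2}s$ except with probability $e^{-t}$. In both cases $F(A)-F(\emptyset)\leq s$ once $\eps_0$ is small in terms of $K$. This is (ii). The total failure probability is at most $(2J+2)e^{-t}\leq N^{-8}$.
\end{proof}

\section{Proof of Lemma~\ref{lem:good}}\label{app:good}

Let $\phi$ be the wired random-cluster measure on $\mathbb Z^d$ with parameters $p=1-e^{-2\beta}$ and $q=2$. It has an infinite cluster almost surely. Giving infinite clusters the spin $+1$, and finite clusters independent uniform spins, produces the zero-field plus state $\mu^+$, whose mean spin is $\rho$ \cite{Grimmett}. Write $\phi^\xi_B$ for the random-cluster measure on a cube $B$ with boundary condition $\xi$. We use three known facts, valid for $d\geq3$ and $\beta>\beta_c(d)$.
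\begin{enumerate}[(F1)]
\item The $\phi$-probability that the restriction to $B_{10K}(0)$ has two distinct clusters of diameter at least $K$ tends to $0$ as $K\to\infty$. This follows from \cite[Theorem~3.1]{Pis}, whose slab hypothesis holds for all $\beta>\beta_c(d)$ by \cite{Bod}.
\item The total variation distance between the restrictions of $\phi^\xi_{B_{2r}(0)}$ and $\phi$ to $B_r(0)$ tends to $0$ as $r\to\infty$, uniformly in $\xi$. This is the mixing theorem of \cite{DGR}, which gives an exponential rate.
\item There is $c>0$ with $0\leq\Cov_{\mu^+}(\sigma_u,\sigma_v)\leq e^{-c\dist(u,v)}$ for all $u,v$. This is the main theorem of \cite{DGR}.
\end{enumerate}

Condition on $\omega^1,\omega^2$, and consider a block $x\in S$ that satisfies (G1). In each replica, a vertex of $B_{3K}(z_x)$ lies either in the local giant or in a cluster of diameter less than $K$. Clusters of the second kind do not reach the boundary of $B_{10K}(z_x)$. So they are clusters of the whole configuration, and they are distinct for distinct $x\in S$.

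Condition also on the spins of all other clusters, which fixes the labels. On $B_{3K}(z_x)$, the configuration $\lambda^i(x)\sigma^i$ equals $+1$ on the local giant and has independent uniform signs on the small clusters. Conditions (G2) and (G3) depend only on these values and on the marks in $B_{3K}(z_x)$. Therefore
\[
\Pb_0(\text{all blocks of $S$ are bad}\mid\omega^1,\omega^2)=\prod_{x\in S}b_x,
\]
where $b_x\in[0,1]$ depends only on the restrictions of $\omega^1,\omega^2$ to $B_{10K}(z_x)$, and $b_x=1$ if (G1) fails. By the domain Markov property and (F2), it is enough to show that the expectation of $b_x$ under $\phi\otimes\phi$ tends to $0$ as $K\to\infty$.

With probability tending to $1$, an infinite cluster meets $B_K(z_x)$ in both replicas. Together with (F1), this gives (G1), with both local giants in infinite clusters. In that case the normalised spins described above have the same conditional law as the spins in the construction of $\mu^+$. So it remains to check (G2) and (G3) for two independent samples from $\mu^+$, with both labels equal to $+1$.

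Condition (G2) holds with probability tending to $1$ by (F3) and Chebyshev's inequality. For (G3), take a finite cube with plus boundary condition. By Lemma~\ref{lem:swap}, the probability that links join $u$ to $v$ there is $\E[\Delta_u\Delta_v]=\frac12\Cov(\sigma_u,\sigma_v)$. Letting the cube grow and using (F3), the local condition (G3) fails with probability at most $(2K)^d(2K+1)^de^{-cK}$. This tends to $0$.\qed

\section{Proof of Lemma~\ref{lem:local}}\label{app:local}

A positive function $W$ on $\{0,1\}^D$ is \emph{log-supermodular} if $W(x\vee y)W(x\wedge y)\geq W(x)W(y)$ for all $x,y$. It suffices to check this for $x,y$ that differ in two coordinates. Ferromagnetic Ising weights with arbitrary fields are log-supermodular, and summing out variables preserves this property \cite{KR}.

\begin{theorem}[Liu and Yin {\cite[Theorem~1.2]{LY}}]\label{thm:LY}
Let $D\geq2$, and let $W:\{0,1\}^D\to\mathbb Q_{>0}$ be log-supermodular. Suppose that its values have bit length at most $B$, and that it is given by an exact evaluator of cost $T_W$. For $\zeta\in(0,1/2]$, one can sample proportionally to $W$ within total variation distance $\zeta$, and estimate $\sum_xW(x)$ within relative error $\zeta$ with probability at least $1-\zeta$, in time
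\[
\exp\big(O(D^{1/3}\log^{4/3}(D+B))\big)\,\mathrm{poly}(D,B,T_W,1/\zeta).
\]
The algorithms access $W$ only through the evaluator.
\end{theorem}

Call an exponent $a$ \emph{feasible} if Lemma~\ref{lem:local} holds for it with every $c$. Exhaustive enumeration shows that $a=1$ is feasible. We show that if $a$ is feasible, then so is every $a'<3+a/d$. The iterates of $a\mapsto3+a/d$ increase to $3d/(d-1)$. So a constant number of such steps proves the lemma.

\emph{A separator.} Let $|S|\leq cL^{a'}$ and $\ell=\lfloor L^{a/d}\rfloor$. Take coordinates in $\{0,\dots,n-1\}$. For each residue $i$ modulo $\ell$, consider the vertices of $S$ that have a coordinate congruent to $i$. By averaging, one of these sets, say $X$, has
\[
D:=|X|\leq d|S|/\ell=O(L^{a'-a/d}).
\]
Each component $Y$ of $S\setminus X$ lies in a box of side at most $2\ell$, so $|Y|\leq2^dL^a$.

Identify the configurations on $X$ with $\{0,1\}^D$. Let $W(x)$ be the contribution to $Z_S^\tau$ of the configurations that equal $x$ on $X$. Then $W$ is log-supermodular and $|\log W|\leq\mathrm{poly}(L)$. Moreover, $W(x)$ is an explicit factor times the product of the partition functions of the components $Y$, with boundary conditions given by $x$ and $\tau$.

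\emph{An evaluator.} Let $\alpha=2^{-\lceil c'L\rceil}$, where $c'$ is a large constant. Use the feasibility of $a$, and take medians of $\mathrm{poly}(L)$ runs. In time $e^{O(L)}$ this gives a positive rational $\widehat W(x)$ with $\mathrm{poly}(L)$ bits such that
\[
|\log\widehat W(x)-\log W(x)|\leq\alpha
\]
except with probability $2^{-D}\alpha$. We store each value when it is first requested. This is equivalent to drawing the whole table in advance, and with probability at least $1-\alpha$ all its entries are accurate.

The table need not be log-supermodular, so we correct it. With $|x|$ denoting the number of ones in $x$, put
\[
\widetilde W(x)=\widehat W(x)\,(1+8\alpha)^{\binom{|x|}2}.
\]
For an accurate table, every mixed second difference of $\log\widehat W$ is at least $-4\alpha$. The correction adds $\log(1+8\alpha)\geq4\alpha$ to each of them. So $\widetilde W$ is log-supermodular, has $\mathrm{poly}(L)$-bit values, and satisfies $|\log\widetilde W-\log W|\leq(1+4D^2)\alpha$.

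\emph{Sampling and counting.} Apply Theorem~\ref{thm:LY} to $\widetilde W$ with $\zeta=\alpha$, or enumerate if $D<2$. We stop the run at its time bound, in case the table is inaccurate. Since $a'-a/d<3$, we have $D^{1/3}\log^{4/3}(D+B)=o(L)$. The total time is therefore $e^{O(L)}$. This gives an estimate of $Z_S^\tau$ and a sample of the spins on $X$. We complete the sample on each component $Y$ using the feasibility of $a$. For large $c'$, the errors and failure probabilities sum to at most $e^{-cL}$. Hence $a'$ is feasible.\qed

\end{document}
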